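\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\xh}{x_{\rm h}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\Uo}{U^{\rm out}}
\newcommand{\Ui}{U^{\rm in}}
\newcommand{\lsa}{\lessapprox}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$ \underline{#1}\par\nopagebreak}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
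\newtheorem{col}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Non-uniqueness for the 3-D non-resistive MHD system]
{On the non-uniqueness of Leray--Hopf solutions to the 3-D non-resistive MHD system with initial data near equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional viscous, non-resistive MHD system, with no external force, has a continuum of Leray--Hopf solutions with the same initial datum. The initial velocity is zero, and the initial magnetic field is arbitrarily close to $e_3$ in $H^s$, for any given $s<3/2$. The system is well-posed for $s>3/2$, so this exponent is the sharp threshold for uniqueness. It lies one derivative above the scaling exponent. The solutions have bounded velocity, satisfy the energy equality, and are limits of smooth solutions. The datum is a nested sequence of long hollow pinches. A fixed point argument balances them near rest, and a sign argument shows that a release of energy in one pinch sets off the next larger one.
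\end{abstract}

\maketitle

\section{Introduction}

We study the uniqueness of finite energy solutions to the incompressible magnetohydrodynamic (MHD) system with viscosity and without resistivity, for data near the equilibrium $(e_3,0)$:
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\p_tb+u\cdot\na b=b\cdot\na u,\qquad (t,x)\in\R^+\times\R^3,\\
&\p_tu+u\cdot\na u-\Delta u+\na p=b\cdot\na b,\\
&\dive u=\dive b=0,\\
&(b,u)|_{t=0}=(b_0,u_0).
\end{aligned}\right.
\end{equation}
The unknowns are the magnetic field $b$, the velocity $u$ and the total pressure $p$.

Local well-posedness holds when the magnetic field has $H^s$ regularity with $s>3/2$; see Fefferman, McCormick, Robinson and Rodrigo \cite{FMRR1,FMRR2}, and \cite{XZ} for the case of a background field. Chemin et al.\ \cite{CMRR} reached the Besov space $B^{3/2}_{2,1}$. Califano and Chiuderi \cite{CC} conjectured that a plasma dissipates energy at a rate that does not depend on the resistivity, which suggests that \eqref{mhd} can stand in for the weakly resistive system. In this spirit, Lin, Xu and Zhang \cite{LXZ} (in the plane) and Xu and Zhang \cite{XZ} constructed global solutions near a uniform field under an admissibility condition. Abidi and Zhang \cite{AZ} removed that condition for small $C^3_c$ perturbations of $e_3$, and Deng and Zhang \cite{DZ} obtained decay rates.

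All these results need $3/2$ derivatives on $b_0$. The scaling of the system suggests only $1/2$, and the energy controls none. Norm inflation is known in several ranges of exponents, by Chen, Nie and Ye \cite{CNY} and more recently \cite{WYY,BGG,Wang}. These results compare smooth solutions with different data. They leave open whether a datum with fewer than $3/2$ derivatives still determines its solution.

The known non-uniqueness results for viscous MHD are of another kind. Convex integration gives solutions outside the energy class \cite{LZZ}. Xu and Zhang \cite{XuZ} obtained non-unique Leray--Hopf solutions with an external force, following Albritton, Bru\'e and Colombo \cite{ABC}. For the unforced Navier--Stokes equations, which are the case $b=0$, non-unique Leray--Hopf solutions were constructed by Hou, Wang and Yang \cite{HWY} with computer assistance, and by Hou, Qin, Song and Zhang \cite{HQSZ} through a cascade. There the initial velocity necessarily lies outside $L^3$. Our goal is to show that, without resistivity, uniqueness fails for a fluid initially at rest, all the way up to the exponent $3/2$.

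\begin{defi}\label{defLH}
A Leray--Hopf solution of \eqref{mhd} on $[0,T]$ is a distributional solution such that $(b-e_3,u)$ is weakly continuous with values in $L^2(\R^3)$, $\na u\in L^2(]0,T[\times\R^3)$, and for all $t\le T$
\begin{equation}\label{energy}
\|b(t)-e_3\|_{L^2}^2+\|u(t)\|_{L^2}^2+2\int_0^t\|\na u\|_{L^2}^2\,dt'\le\|b_0-e_3\|_{L^2}^2+\|u_0\|_{L^2}^2 .
\end{equation}
\end{defi}

Our main result is the following.

\begin{thm}\label{thm1}
Let $s\in[0,3/2[$, $q\in[2,\infty[$ and $\epsilon_0>0$. There exist $T>0$ and a divergence free field $b_0$, smooth outside the origin and equal to $e_3$ for $|x|\ge\epsilon_0$, with
\[
\|b_0-e_3\|_{H^s}+\|b_0-e_3\|_{L^q}\le\epsilon_0,
\]
such that \eqref{mhd} with initial datum $(b_0,0)$ has a continuum of distinct Leray--Hopf solutions on $[0,T]$. Each of them satisfies \eqref{energy} with equality, and
\[
(b-e_3,u)\in C([0,T];L^2),\qquad u\in L^\infty(]0,T[\times\R^3),\qquad\na u\in L^4(]0,T[\times\R^3).
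\]
Each is the limit in $L^2_{\rm loc}$ of smooth solutions of \eqref{mhd} on $[0,T]$ whose data converge to $(b_0,0)$ in $H^s\cap L^q$. Two of them differ on every interval $[0,t]$, $t>0$.
\end{thm}

\begin{rmk}
(1) The exponent is sharp within the Leray--Hopf class. If $s>3/2$, the local solution $(b,u)$ has $\na u\in L^2_t(L^\infty)$ and $\na b\in L^\infty_t(L^3)$. By the usual weak--strong computation, its difference $(c,v)$ with any Leray--Hopf solution with the same datum obeys
\[
\|(c,v)(t)\|_{L^2}^2\le C\int_0^t\bigl(\|\na u\|_{L^\infty}+\|\na b\|_{L^3}^2\bigr)\|(c,v)\|_{L^2}^2\,dt',
\]
and so vanishes.

(2) The phenomenon is caused by the absence of resistivity. If $\eta\Delta b$, $\eta>0$, is added to the first equation, then data in $H^1$ have a unique solution for a short time (see \cite{ST}). On the other hand, the computation in (1) shows that a smooth solution of \eqref{mhd} is the $L^2$ limit of resistive solutions as $\eta\to0$. By a diagonal argument, every solution in Theorem \ref{thm1} is a vanishing resistivity limit with data tending to $(b_0,0)$.

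(3) Some of the ideas are borrowed. That instability leads to non-uniqueness is the principle of Jia and \v Sver\'ak \cite{JS} and of \cite{ABC}. Passing information outward through a sequence of separated scales goes back to Palasek \cite{Pa} and Coiculescu and Palasek \cite{CP}, and it also underlies \cite{HQSZ}. We use the class of purely swirling fields studied by Lei \cite{Lei}, the classical interchange instability \cite{BFKK}, the far field of a force-free body in Stokes flow \cite{Ba}, and the Lyapunov--Perron method. Our own ingredient is the way these are coupled: the far field of a pinch is proportional to its energy. It therefore has a known sign, even when the pinch is in a nonlinear regime that we cannot describe.

(4) The solutions are local in time and $b_0$ is unbounded at the origin. We prove nothing about the endpoint $s=3/2$, the planar case, or the blow-up of smooth solutions.
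\end{rmk}

\noindent{\bf Notation.} We write $x=(x_1,x_2,z)$, $\xh=(x_1,x_2,0)$, $r=|\xh|$ and $x^\perp=(-x_2,x_1,0)$. The Leray projector is $\mathbb P$, and $[\,\cdot\,]_{1/2}$ is the $C^{1/2}$ seminorm. The construction has a large parameter $N$. We write $a\lesssim b$ if $a\le Cb$, and $a\lsa b$ if $a\le N^Cb$. Here $C$ depends only on the two functions $g,\chi$ fixed below and on the number of derivatives involved.

\section{Axisymmetric formulation of \eqref{mhd}}\label{S2}

A function is called \emph{symmetric} if it depends only on $(r,|z|)$. A vector field is called symmetric if $v=v_re_r+v_ze_3$, where $v_r$ and $zv_z$ are symmetric functions. Such a field satisfies
\begin{equation}\label{sym1}
|v_r|\le r|\na v|,\qquad|\na(rv_r)|\le2r|\na v| .
\end{equation}
If it is divergence free, then $\p_r(rv_r)=-r\p_zv_z$. Hence on any cylinder $Q=\{r\le R,\ |z|\le R\}$,
\begin{equation}\label{sym2}
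|v_r|\le\tfrac r2\|\p_zv_z\|_{L^\infty(Q)},\qquad|v_z|\le|z|\,\|\p_zv_z\|_{L^\infty(Q)} .
\end{equation}

We use four parameters, chosen in this order: $r_0$ small, $N$ large, $\la$ large, $\ell$ small. Set
\begin{equation}\label{par}
\begin{gathered}
K=N^3,\qquad L=e^{\sqrt N},\qquad\ka=e^{-N},\qquad\theta=L^{-7/4},\\
\la_m=\la K^m,\qquad\ell_m=\ell\ka^m,\qquad t_m=N^2/\la_m\qquad(m\ge-1).
\end{gathered}
\end{equation}
Any power of $N$ is small compared with any positive power of $L$. Any power of $L$ is small compared with any positive power of $\ka^{-1}$. The letter $\omega$ denotes quantities that, for fixed $N$, can be made arbitrarily small by the choice of $\la$ and then $\ell$, uniformly in the indices $m,n$ and the profiles below. We always arrange that $\omega\le\ka^5$.

Let $\beta$ be smooth, with $\beta=0$ on $[0,1]$ and $\beta=1$ on $[2,\infty[$. The field
\[
B_0=\tfrac12\curl\bigl(\beta(|x|/r_0)\,x^\perp\bigr)
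\]
vanishes for $|x|\le r_0$ and equals $e_3$ for $|x|\ge2r_0$. Fix a nonzero $g\in C_c^\infty(]1,2[)$ and an even $\chi\in C_c^\infty(]-1,1[)$ with $\chi(0)=1$, both with values in $[0,1]$. Put
\[
\bar\Pi=g(r)\chi(z/L),\qquad\bar\rho=\bar\Pi^2,\qquad\bar E=\tfrac12\int r^2\bar\rho\,dx .
\]
A \emph{profile} is a smooth symmetric function $\pi$ with $|\pi|\le2$ and $\supp\pi\subset\supp\bar\Pi$. Given profiles $\pi_0,\dots,\pi_n$, we consider the smooth data
\begin{equation}\label{data}
u_0=0,\qquad b_0=B_0+\sum_{m=0}^n\la_m^{1/2}\ell_m^{-1}\pi_m(x/\ell_m)\,x^\perp .
\end{equation}
The $m$-th term is called \emph{layer} $m$. All the terms have disjoint supports. We use the following local result.

\begin{prop}[Proposition 6.1 of \cite{XZ}; see also \cite{AZ}]\label{local}
Let $b_0-e_3$ and $u_0$ be divergence free fields in $H^s$, $s>3/2$. Then \eqref{mhd} has a unique maximal solution with $(b-e_3,u)\in C([0,T^*[;H^s)$ and $\na u\in L^2_{\rm loc}([0,T^*[;H^s)$. If $T^*<\infty$, then $\int_0^{T^*}(\|\na u\|_{L^\infty}+\|b\|_{L^\infty}^2)\,dt=\infty$.
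\end{prop}

Let $(b,u)$ be the solution with data \eqref{data}. The first equation of \eqref{mhd} is linear in $b$, so $b$ splits into pieces issuing from the terms of \eqref{data}, and their supports stay disjoint. Changing the sign of one piece changes neither $b\cdot\na b$ nor $u$. An isometry that preserves the origin and the $z$-axis maps each term of \eqref{data} to plus or minus itself. By uniqueness, $u$ is therefore symmetric. It then commutes with the field $x^\perp$, and $x^\perp\cdot\na x^\perp=-\xh$. Thus $b=B+\sum_m\Pi_mx^\perp$, and with $\rho_m=\Pi_m^2$,
\begin{equation}\label{red}
\left\{\begin{aligned}
&\p_t\Pi_m+u\cdot\na\Pi_m=0,\qquad\p_tB+u\cdot\na B=B\cdot\na u,\\
&\p_tu+u\cdot\na u-\Delta u+\na p=B\cdot\na B-\textstyle\sum_m\rho_m\xh .
\end{aligned}\right.
\end{equation}
Each $\rho_m$ behaves like a transported density attracted by the axis.

For $\varepsilon>0$, let
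\[
\cU_\varepsilon F(t)=\int_0^{t/\varepsilon}e^{\varsigma\Delta}\mathbb PF(t-\varepsilon\varsigma)\,d\varsigma .
\]
This is the solution of $\varepsilon\p_tV-\Delta V=\mathbb PF$, $V(0)=0$. We decompose
\[
u=W+\sum_mU_m,\qquad U_m=\cU_1(-\rho_m\xh),\qquad W=\cU_1(B\cdot\na B-u\cdot\na u),
\]
and set
\[
\Uo_m=W+\sum_{j<m}U_j,\qquad\Ui_m=\sum_{j>m}U_j,\qquad U_{\ge m}=U_m+\Ui_m .
\]
The sums $\rho_{>m}$ and $\rho_{\ge m}$ are defined likewise.

We shall mostly work \emph{in the units of layer $m$}. This means that we use the time $\tau=\la_mt$ and measure lengths in $\ell_m$, velocities in $\la_m\ell_m$, densities in $\la_m\ell_m^{-2}$ and energies in $\la_m\ell_m^3$, keeping the same letters. In these units $\rho_m(0)=\pi_m^2$, and
\[
\p_\tau\rho_j+u\cdot\na\rho_j=0,\qquad U_j=\cU_{\varepsilon_m}(-\rho_j\xh),\qquad\varepsilon_m=\la_m\ell_m^2\le\la\ell^2 .
\]
Moreover, at all times,
\begin{equation}\label{norms}
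\|\rho_{m+d}\|_{L^a}\lesssim L^{1/a}\bigl(K\ka^{3/a-2}\bigr)^d\qquad(1\le a\le\infty).
\end{equation}
The times $t_{m+1}$, $t_m$, $t_{m-1}$ become $N^{-1}$, $N^2$, $N^5$. The energy unit of layer $m+1$ becomes $K\ka^3$. Integrals of the form $\int\|\na v\|_{L^\infty}dt$ do not depend on the units.

Let $E_m=\frac12\int r^2\rho_m\,dx$ be the magnetic energy of layer $m$ in its own units. Theorem \ref{thm1} rests on the following statement about smooth solutions.

\begin{thm}\label{thm2}
Let $r_0\le1$, and let $N$, $\la$, $\ell^{-1}$ be large enough, in this order. There is a compact set of profiles, contained in a finite dimensional space, with the following property. For every $n\ge1$ it contains profiles $\pi_0,\dots,\pi_n$ such that the solution with data \eqref{data} satisfies
\begin{equation}\label{quiet}
\min_{t\le t_m}E_m(t)\ge\bar E-\tfrac12L^{-3/5}\qquad(0\le m\le n),
\end{equation}
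while the solution with $\pi_n$ replaced by $0$ satisfies
\begin{equation}\label{loud}
\min_{t\le t_m}E_m(t)\le\bar E-L^{-3/5}\qquad(0\le m\le n).
\end{equation}
\end{thm}

A long layer is almost at rest, but it is unstable on its inner side, where $\p_r\bar\rho>0$. In Section \ref{S5} we adjust the profiles so that layer $m$ stays near rest until the time $t_{m-1}$. In Section \ref{S6} we show that, if layer $m+1$ loses energy by the time $t_{m+1}$, then layer $m$ does so by the time $t_m$.

\section{Estimates related to the Stokes operator}\label{S3}

Let
\[
\cD=\{\tfrac12\le r\le3,\ |z|\le2L\}.
\]
Let $H$ be the Hilbert space of symmetric divergence free fields in $L^6$ with norm $\|\phi\|_H=\|\na\phi\|_{L^2}$. For a symmetric force $F$, the Stokes solution $\cS F\in H$ is defined by $(\cS F|\phi)_H=\int F\cdot\phi\,dx$ for all $\phi\in H$. It equals $G*F$, where $G=\frac1{8\pi}(|x|^{-1}{\rm Id}+|x|^{-3}x\otimes x)$.

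The next two lemmas are proved in the Appendix. Their constants do not depend on $\varepsilon$, and suprema are taken over earlier times.

\begin{lem}\label{Lker}
Let $f$ be a symmetric function and $V=\cU_\varepsilon(f\xh)$.

{\rm(1)} If $f$ is supported in $\cD$, then
\[
\|\na V\|_{L^\infty}+[\na V]_{1/2}\lesssim\sup\|f\|_{L^\infty},\qquad
\|V\|_{L^\infty}+\|\na V\|_{L^\infty(|x|\le1/4)}\lesssim\sup\|f\|_{L^2}.
\]

{\rm(2)} If $f$ is supported in $\{|x|\le R\}$ and $\sup\|f\|_{L^1}\le M$, then $|\na^kV(x)|\lesssim MR|x|^{-1-k}$ for $|x|\ge2R$. If also $\sup\|f\|_{L^2}\le Ma^{-3/2}$ with $0<a\le R$, then
\[
\|V\|_{L^\infty}\lesssim M\bigl(1+\log(R/a)\bigr).
\]

{\rm(3)} The field $\bar U=\cU_\varepsilon(-\bar\rho\xh)$ satisfies $\|\na\bar U\|_{L^\infty}\lesssim L^{-1}$ and $\|\p_z^k\bar U\|_{L^\infty}\lsa L^{-1-k}$ for $k=0,1,2$.
\end{lem}

\begin{lem}\label{Linertia}
Let $\p_\tau f=-\dive J$, where $f$ and $J$ are smooth, symmetric and supported in $\{|x|\le R\}$. Then
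\[
\|\cU_\varepsilon(f\xh)-\cS(f\xh)\|_{L^2_\tau(H)}\lesssim\varepsilon^{1/2}\bigl(R^2\|f(0)\|_{L^{6/5}}+R\|J\|_{L^1_\tau(L^{6/5})}\bigr).
\]
\end{lem}

\begin{lem}\label{Lstokes}
Let $\phi\in H$, and let $f$ and $J$ be symmetric and supported in $\cD$. Then
\begin{gather}
\|\phi_r\|_{L^2(\cD)}\lesssim\|\phi\|_H,\qquad\|\phi\|_{L^2(\cD)}\lesssim L^{1/3}\|\phi\|_H,\label{st1}\\
\|\cS(f\xh)\|_H\lesssim\|f\|_{L^2},\qquad\|\cS(\xh\dive J)\|_H\lesssim\|J\|_{L^2},\label{st2}\\
\|\cS(f\xh)\|_H\lesssim L^{1/3}\|\p_zf\|_{L^2}.\label{st3}
\end{gather}
\end{lem}

\begin{proof}
The bounds \eqref{st1} follow from \eqref{sym1} and from $H\subset L^6$. The bounds \eqref{st2} follow from \eqref{sym1} by duality. For \eqref{st3}, write
\begin{equation}\label{grad}
f\xh=\na\Phi-\p_z\Phi\,e_3,\qquad\Phi=-\int_r^\infty f\,r'dr' .
\end{equation}
The gradient does not contribute. The function $\Phi$ is supported in a set of measure $O(L)$, so $\|\p_z\Phi\|_{L^{6/5}}\lesssim L^{1/3}\|\p_zf\|_{L^2}$.
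\end{proof}

The far field of a layer is described by the stresslet
\[
\Sigma=-\p_zG\,e_3=-\frac{(r^2-2z^2)\,x}{8\pi|x|^5}=\frac1{8\pi}\curl\frac{z\,x^\perp}{|x|^3}.
\]
Cutting off the vector potential near the origin gives a fixed $\phi_0\in H$ that equals $\Sigma$ for $|x|\ge1/2$.

\begin{lem}\label{Lfar}
If $\rho\ge0$ is symmetric and supported in $\{|x|\le R\}$ with $R\le1/4$, then on $\cD$
\[
\cS(-\rho\xh)=\Bigl(\frac12\int r^2\rho\,dx\Bigr)\phi_0+O\bigl(R^3\|\rho\|_{L^1}\bigr).
\]
\end{lem}

\begin{proof}
Expand $G(x-y)$ to first order in $y$. By symmetry, $\int y_i\rho\,dy=0$ and $\int y_ky_i\rho\,dy=\frac12\delta_{ki}\int r^2\rho\,dy$ for $i\le2$ and $k\le3$. Finally, $\p_1G\,e_1+\p_2G\,e_2=-\p_zG\,e_3$.
\end{proof}

The linearized dynamics of one layer is governed by the operator
\[
\cL\phi=\cS(\xh\,\phi_r\p_r\bar\rho),\qquad(\cL\phi|\psi)_H=\int r\,\p_r\bar\rho\,\phi_r\psi_r\,dx .
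\]
It is self-adjoint and compact on $H$, and $\|\cL\|\lesssim1$ by \eqref{st1}. Since $|\p_z\bar\rho|\lesssim L^{-1}$, Lemma \ref{Lstokes} also gives
\begin{equation}\label{Lerr}
\|\cS(\xh\,\phi\cdot\na\bar\rho)-\cL\phi\|_H\lesssim L^{-2/3}\|\phi\|_H .
\end{equation}
The next lemma says that a stresslet at the origin excites the instability.

\begin{lem}\label{Lspec}
Let $f_0=\cL\phi_0$. There is $\mu$ with $1\lesssim\mu\lesssim1$ such that the spectral projector $P_*$ of $\cL$ on $[\mu,\mu+N^{-2}]$ satisfies $\|P_*f_0\|_H\gtrsim N^{-1}$.
\end{lem}

\begin{proof}
By homogeneity, $\int_\R\Sigma_r^2\,dz=cr^{-3}$ with $c>0$. Hence, as $L\to\infty$,
\[
(\cL\phi_0|\phi_0)_H\longrightarrow2\pi c\int_1^2\frac{(g^2)'}r\,dr=2\pi c\int_1^2\frac{g^2}{r^2}\,dr>0 .
\]
So there are $c_0,C_0>0$, independent of $N$, with $(\cL\phi_0|\phi_0)_H\ge2c_0\|\phi_0\|_H^2$ and $\|\cL\|\le C_0$. The spectral projection of $\phi_0$ on $[c_0,C_0]$ then has norm $\gtrsim1$, and so has that of $f_0$. It remains to cover $[c_0,C_0]$ by $O(N^2)$ intervals of length $N^{-2}$.
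\end{proof}

\section{Uniform estimates for the solutions of \eqref{red}}\label{S4}

The estimates of this section hold for arbitrary profiles. In particular, they do not require the layers to stay near rest.

\begin{prop}\label{Pglobal}
There is $T\in\,]0,1]$, depending only on $B_0$, with the following property. If $\ell$ is small enough, then for any $n$ and any profiles the solution is smooth on $[0,T]$, and all layers stay in $\{|x|\le r_0/4\}$. Moreover, in the original units,
\begin{equation}\label{glob}
\|u\|_{L^\infty_T(L^\infty)}+\|\na u\|_{L^4_T(L^4)}+\|W\|_{L^4_T(W^{2,4})}\le1,\qquad\|B-e_3\|_{L^\infty_T(W^{1,4})}\le C(B_0).
\end{equation}
\end{prop}

\begin{proof}
Let $\delta_0$ be a small absolute constant. Suppose that on $[0,t]$ the layers lie in $\{|x|\le r_0/4\}$, that $B=0$ for $|x|<r_0/2$, and that
\[
\|W\|_{L^\infty_t(L^\infty)}+\|W\|_{L^4_t(W^{2,4})}\le\delta_0 .
\]
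Let $M_m=C\la_m\ell_mL$, so that $\|\rho_m\|_{L^1}\le M_m$ and $\|\rho_m\|_{L^2}\le M_m\ell_m^{-3/2}$. Lemma \ref{Lker}(2), the Gagliardo--Nirenberg inequality and the $L^2$ estimate for the heat equation give
\begin{gather*}
\|U_m\|_{L^\infty_t(L^\infty)}\lesssim M_m|\log\ell_m|,\\
\|\na U_m\|_{L^4_t(L^4)}^2\lesssim\|U_m\|_{L^\infty_t(L^\infty)}\|\na^2U_m\|_{L^2_t(L^2)}\lesssim\la_m^2L^2\ell_m^{1/2}|\log\ell_m| .
\end{gather*}
By the same lemma, the norm of $\na U_m$ in $W^{1,4}(|x|\ge r_0/2)$ is at most $C(r_0)M_m$. The sum over $m$ of each of these norms is $\omega$. Hence $\|u\|_{L^\infty_t(L^\infty)}+\|\na u\|_{L^4_t(L^4)}\lesssim\delta_0$.

The equation for $B$ only involves $u$ on $\supp B$. Since $W^{1,4}\subset L^\infty$,
\[
\frac d{dt}\|B-e_3\|_{W^{1,4}}\le C(r_0)\|\na u\|_{W^{1,4}(|x|\ge r_0/2)}\bigl(1+\|B-e_3\|_{W^{1,4}}\bigr),
\]
which yields the bound on $B$. Maximal regularity for the heat equation (see \cite{LR}) now gives
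\[
\|W\|_{L^\infty_t(L^\infty)}+\|W\|_{L^4_t(W^{2,4})}\lesssim\|B\cdot\na B-u\cdot\na u\|_{L^4_t(L^4)}\lesssim C(B_0)T^{1/4}+\delta_0^2 .
\]
For small $T$ this is at most $\delta_0/2$, and particles move by at most $T\le r_0/8$. So all three assumptions are improved.

There are finitely many layers, each with bounded density and bounded support. Hence $b$ and each $\na U_m$ are bounded, and $\na u\in L^4_t(L^\infty)$. Proposition \ref{local} then extends the solution up to $T$.
\end{proof}

We take $\la$ so large that $t_{-1}\le T$. By \eqref{glob},
\begin{equation}\label{Wsmall}
\int_0^{t_{-1}}\|\na W\|_{L^\infty}dt\lesssim t_{-1}^{3/4}=\omega .
\end{equation}
For fixed $n$, the $L^2$ estimate for differences shows that $u$ and $\rho_m$ depend continuously on the profiles in $C([0,T];L^2)$. By interpolation with \eqref{glob}, $u$ also depends continuously on them in $L^1_T(L^\infty)$.

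In the units of layer $m$, let $\cQ=\{r\le L^2,\ |z|\le L^2\}$, $\sigma_m=\rho_m-\bar\rho$, and
\[
\Gamma_m(\tau)=\int_0^\tau\|\p_z(\Uo_m)_z\|_{L^\infty(\cQ)},\qquad
\cE_m=\frac{\varepsilon_m}2\|U_{\ge m}\|_{L^2}^2+\frac12\int r^2\rho_{\ge m}\,dx .
\]

\begin{lem}\label{Linner}
Let $\tau_0\le\min(N^8,\la_mT)$ and $\Gamma_m(\tau_0)\le1$. Then the following hold on $[0,\tau_0]$, in the units of layer $m$.

{\rm(1)} The layers $j\ge m$ stay in $\cQ$, and $\|\Ui_m\|_{L^\infty}\lsa\ka L$.

{\rm(2)} We have $\cE_m\lesssim L$, and for $\tau_1\le\tau_2$
\[
\cE_m(\tau_2)+\int_{\tau_1}^{\tau_2}\|U_{\ge m}\|_H^2\le\cE_m(\tau_1)+CL\,\Gamma_m(\tau_2).
\]

{\rm(3)} For $f=\rho_m$, $\rho_{>m}$ or $\sigma_m$, we have $\|\cU_{\varepsilon_m}(f\xh)-\cS(f\xh)\|_{L^2_\tau(H)}\le\omega$.
\end{lem}

\begin{proof}
As long as the layers $j\ge m$ are in $\cQ$, \eqref{norms} and Lemma \ref{Lker}(2) with $a=\ka^d$ give
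\[
\|U_{m+d}\|_{L^\infty}\lesssim N(1+d)L(K\ka)^d .
\]
By \eqref{sym2} and Gronwall's lemma, their particles then satisfy $\max(r,|z|)\lsa L$. This is much less than $L^2$, and (1) follows.

Next, $\frac d{d\tau}\frac12\int r^2\rho_{\ge m}\,dx=\int\rho_{\ge m}\xh\cdot u\,dx$. Adding the energy identity for $U_{\ge m}$ and using \eqref{sym2}, we get
\[
\frac d{d\tau}\cE_m+\|U_{\ge m}\|_H^2=\int\rho_{\ge m}\xh\cdot\Uo_m\,dx\le\|\p_z(\Uo_m)_z\|_{L^\infty(\cQ)}\,\cE_m .
\]
Since $\cE_m(0)\lesssim L$, this proves (2).

Finally, $\|\rho_{\ge m}\|_{L^{6/5}}\lesssim L$ by \eqref{norms}, and $\int_0^{\tau_0}\|u\|_{L^\infty(\cQ)}\lesssim L^2$. So (3) follows from Lemma \ref{Linertia}, with $J=\rho_mu$ or $J=\rho_{>m}u$.
\end{proof}

\section{Solutions of \eqref{red} that stay near rest}\label{S5}

We measure the motion of layer $m$, in its own units, by
\[
d_m[v](t)=\int_0^{\la_mt}\sup_{\cD}\bigl(|v_r|+L^{-1}|v_z|\bigr)\,d\tau .
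\]
For symmetric divergence free $v$, \eqref{sym2} gives $d_m[v]\lesssim\int\|\p_zv\|_{L^\infty}$. If $d_m[u](t)\le1/4$, then layer $m$ stays in $\cD$ up to time $t$. Since $\p_\tau\sigma_m+u\cdot\na\sigma_m=-u\cdot\na\bar\rho$, we also have
\begin{equation}\label{sigma}
\|\sigma_m(t)\|_{L^\infty}\lesssim\|\sigma_m(0)\|_{L^\infty}+d_m[u](t).
\end{equation}

Let $P$ be the spectral projector of $\cL$ on $]N^{-5},\infty[$. Its range is finite dimensional. Let $\mathbb B$ be the closed ball of radius $L^{-1/8}\theta$ in that range. For $\xi\in\mathbb B$, put
\[
\zeta=\cL^{-1}\xi\in PH,\qquad\pi^\xi=\bar\Pi-\zeta_r\p_r\bar\Pi .
\]
Elliptic regularity and \eqref{st1} give $\|\na\cL\phi\|_{H^{k+1}}\lesssim\|\na\phi\|_{H^k}$. Writing $\zeta=\cL^k(\cL^{-k-1}\xi)$, we see that $\pi^\xi$ is smooth and that $\|\pi^\xi-\bar\Pi\|_{H^3}\lsa L^{-1/8}\theta$. So $\pi^\xi$ is a profile. If $\pi_m=\pi^\xi$, then $\sigma_m(0)=-\zeta_r\p_r\bar\rho+(\zeta_r\p_r\bar\Pi)^2$, and hence
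\begin{equation}\label{init}
\|\sigma_m(0)\|_{W^{1,\infty}}\le\theta,\qquad\|\cS(-\sigma_m(0)\xh)-\xi\|_H\le\theta^2 .
\end{equation}

\begin{prop}\label{Pquiet}
For every $n$ there exist $\xi_0,\dots,\xi_n\in\mathbb B$ such that the solution with profiles $\pi_m=\pi^{\xi_m}$ satisfies $d_m[u](t_{m-1})\le\theta$ for $0\le m\le n$.
\end{prop}

\begin{proof}
For $\boldsymbol\xi=(\xi_0,\dots,\xi_n)\in\mathbb B^{n+1}$ and $t\le t_{-1}$, let
\[
Z(t)=\theta^{-1}\max_md_m[u]\bigl(\min(t,t_{m-1})\bigr).
\]
This function is continuous in $(t,\boldsymbol\xi)$ and nondecreasing in $t$, and $Z(0)=0$. In the units of layer $m$, write $U_m=\bar U+V_m$ with $V_m=\cU_{\varepsilon_m}(-\sigma_m\xh)$. Let $y_m=\cS(-\sigma_m\xh)$, and define $\cN_m$ by
\begin{equation}\label{ode}
\p_\tau y_m=\cS(\xh\,u\cdot\na\bar\rho)+\cS\bigl(\xh\dive(\sigma_mu)\bigr)=\cL y_m+\cN_m .
\end{equation}

\step{The estimate of $\cN_m$}
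Assume that $t\le t_{m-1}$ and $Z(t)\le2$. We claim that
\begin{equation}\label{Nest}
\int_0^{\la_mt}\|\cN_m\|_H\,d\tau\lsa L^{-1/6}\theta .
\end{equation}
Up to time $t$, each layer $j\le m$ stays in $\cD$ in its own units. In these units, \eqref{sigma}, \eqref{init} and Lemma \ref{Lker} give
\begin{equation}\label{calm}
\begin{gathered}
\|\sigma_j\|_{L^\infty}+\|\na V_j\|_{L^\infty}+[\na V_j]_{1/2}+\|\p_zU_j\|_{L^\infty}\lesssim\theta,\\
\|\na U_j\|_{L^\infty}\lesssim L^{-1},\qquad[\na U_j]_{1/2}\lesssim1 .
\end{gathered}
\end{equation}
Since $\sum_{j\le m}\la_jt\lesssim N^5$, we deduce with \eqref{Wsmall} that
\begin{equation}\label{Gam}
\Gamma_m+\Gamma_{m+1}\lsa\theta\quad\text{up to time }t.
\end{equation}
So Lemma \ref{Linner} applies at the levels $m$ and $m+1$.

Now pass to the units of layer $m$. For $j<m$, symmetry gives $U_j(0)=0$ and shows that $\na U_j(0)$ is a multiple of ${\rm diag}(1,1,-2)$. Also, $[\na U_j]_{1/2}\lesssim K^{j-m}\ka^{(m-j)/2}$. Together with \eqref{Wsmall}, this yields
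\[
\Uo_m=\gamma(\tau)(x_1,x_2,-2z)+v,\qquad\int|\gamma|\,d\tau\lsa\theta,\qquad\int\|v\|_{L^\infty(\cD)}d\tau\le\ka^{1/3}.
\]
Insert $u=y_m+(V_m-y_m)+\bar U+\Ui_m+\Uo_m$ in the first term of \eqref{ode}. We bound each contribution to \eqref{Nest}, using $\|\sigma_m\|_{L^2}\lesssim L^{1/2}\theta$.
\begin{itemize}
\item By \eqref{Lerr} and \eqref{st2}, $y_m$ contributes $\lsa L^{-2/3}\cdot L^{1/2}\theta=L^{-1/6}\theta$.
\item By Lemma \ref{Linner} and \eqref{st2}, $V_m-y_m$, $\Ui_m$ and $v$ contribute at most $\ka^{1/4}$.
\item By Lemma \ref{Lker}(3) and $\p_r(r\bar U_r)=-r\p_z\bar U_z$, we have $|\p_z(\bar U\cdot\na\bar\rho)|\lsa L^{-3}$. By \eqref{st3}, $\bar U$ contributes $\lsa L^{1/3}L^{-5/2}\le L^{-1/6}\theta$.
\item We have $\|\p_z(r\p_r-2z\p_z)\bar\rho\|_{L^2}\lesssim L^{-1/2}$. By \eqref{st3}, the linear field contributes $\lsa L^{1/3}L^{-1/2}\theta=L^{-1/6}\theta$.
\end{itemize}
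Finally, $\int\|u\|_{L^\infty(\cD)}\le Ld_m[u]\le2L\theta$. By \eqref{st2}, the second term of \eqref{ode} contributes $\lesssim L^{3/2}\theta^2=L^{-1/4}\theta$. This proves \eqref{Nest}.

\step{The choice of $\boldsymbol\xi$}
Let $\psi:\R\to[0,1]$ be continuous, equal to $1$ on $]-\infty,1]$ and to $0$ on $[2,\infty[$. Define
\[
\Psi_m(\boldsymbol\xi)=P\bigl(\xi_m-y_m(0)\bigr)-\int_0^{N^5}\psi\bigl(Z(\tau/\la_m)\bigr)e^{-\tau\cL}P\cN_m(\tau)\,d\tau .
\]
By \eqref{init} and \eqref{Nest}, $\|\Psi_m\|_H\lsa L^{-1/6}\theta$. So $\Psi=(\Psi_0,\dots,\Psi_n)$ is a continuous map of $\mathbb B^{n+1}$ into itself. Let $\boldsymbol\xi$ be a fixed point, given by Brouwer's theorem.

Suppose that $Z(t)\le1$, and let $\tau\le\la_m\min(t,t_{m-1})$. Duhamel's formula and the fixed point equation give
\[
Py_m(\tau)=-\int_\tau^{N^5}\psi\bigl(Z(\varsigma/\la_m)\bigr)e^{(\tau-\varsigma)\cL}P\cN_m(\varsigma)\,d\varsigma .
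\]
On the other hand, $\|e^{\tau\cL}(1-P)\|\le e$ for $0\le\tau\le N^5$, and $\|(1-P)y_m(0)\|_H\le\theta^2$. Hence
\begin{equation}\label{ysmall}
\|y_m(\tau)\|_H\lsa L^{-1/6}\theta .
\end{equation}

\step{The closure of the estimate}
Still assuming $Z(t)\le1$, we use the interpolation inequality $\|\na V\|_{L^\infty}\lesssim\|V\|_H^{1/4}[\na V]_{1/2}^{3/4}$. With \eqref{calm}, \eqref{ysmall} and Lemma \ref{Linner}(3), it gives, in the units of layer $j$,
\[
\int_0^{\tau}\|\na V_j\|_{L^\infty}\lsa\tau L^{-1/24}\theta+\omega\tau^{7/8}\qquad\bigl(\tau\le\la_j\min(t,t_{j-1})\bigr).
\]
For $j\le m$, take $\tau=\la_j\min(t,t_{m-1})\le N^5K^{j-m}$ and sum over $j$. Adding the contributions of $\bar U$, $W$ and $\Ui_m$, we obtain
\[
d_m[u]\bigl(\min(t,t_{m-1})\bigr)\lsa L^{-1/24}\theta+L^{-2}+\omega+\ka L .
\]
The right-hand side is $\lesssim L^{-1/24}\theta$, so $Z(t)\le1/2$. By continuity, $Z\le1$ on $[0,t_{-1}]$.
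\end{proof}

\begin{col}\label{Cquiet}
For the solution of Proposition \ref{Pquiet}, the bounds \eqref{calm} and \eqref{Gam} hold up to time $t_{m-1}$. On the same interval, in the units of layer $m$,
\begin{gather}
E_m\ge\bar E-CL^{-3/4},\qquad\cE_m(0)\le\bar E+CL^{-3/4},\qquad\int\|U_{\ge m}\|_H^2\,d\tau\lsa L^{-3/4},\label{Eq}\\
|\p_r\rho_m|+L|\p_z\rho_m|\lesssim1 .\label{reg}
\end{gather}
\end{col}

\begin{proof}
We have $|E_m-\bar E|\lesssim L\theta=L^{-3/4}$, and the layers $j>m$ have initial energy $O(K\ka^3L)$. With \eqref{Gam} and Lemma \ref{Linner}(2), this gives \eqref{Eq}.

By Lemma \ref{Linner}(1) at level $m+1$, the layers $j>m$ stay in $\{|x|\le2\ka L^2\}$. So $|\na\Ui_m|\le\ka$ on $\cD$, by Lemma \ref{Lker}(2). With \eqref{calm} and \eqref{Wsmall}, we get
\[
\int\|\na u\|_{L^\infty(\cD)}\lsa L^{-1},\qquad\int\|\p_zu\|_{L^\infty(\cD)}\lsa\theta .
\]
Differentiate the transport equation. The first bound gives $|\na\rho_m|\lesssim1$. The second then gives $|\p_z\rho_m|\lesssim L^{-1}$.
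\end{proof}

\section{Propagation of the instability from one layer to the next}\label{S6}

Unprimed letters now refer to the solution of Proposition \ref{Pquiet}. Primed letters refer to the solution with the same $\pi_0,\dots,\pi_{n-1}$ and with $\pi_n=0$. We write $\delta u=u'-u$, and similarly for the other unknowns.

\begin{prop}\label{Pcascade}
For each $0\le m\le n$, there is a time $t\le t_m$ at which $\cE_m'\le\bar E-L^{-3/5}$.
\end{prop}

\begin{proof}
For $m=n$ we have $\cE_n'=0$. Let $m<n$, and assume the statement for $m+1$. We work in the units of layer $m$ and drop the index $m$ from $\Uo_m$ and $\Ui_m$. Set
\[
X(\tau)=\sup_{[0,\tau]}\|\delta\rho_m\|_{L^2},\qquad A(\tau)=\max_{j<m}d_j[\delta u](\tau/\la_m),
\]
with $A=0$ if $m=0$. Let $S\le N^2$ be the largest time such that, on $[0,S]$,
\begin{equation}\label{boot}
X\le L^{-1/4},\qquad A\le L^{-1},\qquad d_m[\delta u]\le L^{-1/5}.
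\end{equation}
On this interval the layers $j\le m$ of both solutions stay in $\cD$, in their own units. They satisfy $\delta\rho_j(0)=0$ and
\begin{equation}\label{diff}
\p_\tau\delta\rho_j+u'\cdot\na\delta\rho_j=-\delta u\cdot\na\rho_j .
\end{equation}

\step{The estimate of the outer layers}
By \eqref{diff} and \eqref{reg}, $\|\delta\rho_j\|_{L^\infty}\lesssim A$ for $j<m$, in the units of layer $j$. Lemma \ref{Lker}(1), \eqref{Wsmall} and $N^2/K=N^{-1}$ give
\begin{equation}\label{out}
\int_0^\tau\|\na\delta\Uo\|_{L^\infty}\lesssim N^{-1}A+\omega,\qquad
\|\delta U_m\|_{L^\infty}+\|\na\delta U_m\|_{L^\infty(|x|\le1/4)}\lesssim X .
\end{equation}
With \eqref{Gam}, it follows that
\begin{equation}\label{Gamp}
\Gamma_m'\lsa\theta+A,\qquad\Gamma_{m+1}'\lsa\theta+A+X .
\end{equation}
So Lemma \ref{Linner} applies to both solutions at the levels $m$ and $m+1$. In particular, the layers $j>m$ lie in $\{|x|\le2\ka L^2\}$, and their total mass is $O(K\ka L)$. By Lemma \ref{Lker}(2),
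\[
|\delta\Ui(x)|\lsa\ka^2L^3|x|^{-1}\qquad(|x|\ge\tfrac12).
\]
For $j<m$, the set $\cD$ of layer $j$ is $\ka^{j-m}\cD$ in the present units. On it $|x|\ge(2\ka)^{-1}$, and $d_j[v]\lesssim\ka\int\|v\|_{L^\infty(\ka^{j-m}\cD)}d\tau$. We use this bound for $\delta U_m$ and $\delta\Ui$, and \eqref{out} for $\delta\Uo$. The result is $A\le CN^{-1}A+N^C(\ka X+\ka^4L^3)$, whence
\begin{equation}\label{A}
A\lsa\ka X+\ka^4L^3 .
\end{equation}
The same bounds give $\int_0^S\|\delta u\|_{L^\infty(\cD)}\lsa L^{-1/4}$. Thus the last two conditions in \eqref{boot} hold strictly, and either $S=N^2$ or $X(S)=L^{-1/4}$. Since $d_m[u]\le\theta$, we also have
\begin{equation}\label{up}
\int_0^S\|u'\|_{L^\infty(\cD)}\lsa L^{-1/4}.
\end{equation}

\step{The equation for the difference}
Define
\[
Y=\cS(-\delta\rho_m\xh),\qquad h=\frac12\int r^2(\rho_{>m}-\rho'_{>m})\,dx .
\]
By Lemma \ref{Linner}(2), $|h|\lesssim K\ka^3L$. On $\cD$ we write
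\[
\delta u=Y-h\phi_0+w,\qquad w=(\delta U_m-Y)+(\delta\Ui+h\phi_0)+\delta\Uo .
\]
We estimate the three terms of $w$ in $L^1(0,\tau;L^2(\cD))$. The first is $\omega$, by Lemma \ref{Linner}(3). The second is $\lsa\ka^4L^8$, by the same result and Lemma \ref{Lfar}. The third is $\lesssim L^{3/2}(A+\omega)$, by \eqref{out}. In view of \eqref{A},
\begin{equation}\label{w}
\int_0^\tau\|w\|_{L^2(\cD)}\le\ka^{1/2}X(\tau)+\ka^{7/2}.
\end{equation}
By \eqref{reg} and \eqref{st1}, $\|\phi\cdot\na\rho_m\|_{L^2}\lesssim\|\phi\|_H$ for $\phi\in H$. Hence \eqref{diff} and \eqref{w} imply
\begin{equation}\label{X}
X(\tau)\lesssim\int_0^\tau\bigl(\|Y\|_H+|h|\bigr)+\ka^{7/2}.
\end{equation}
Next, $\p_\tau Y=\cS(\xh\,\delta u\cdot\na\bar\rho)+\cS\bigl(\xh\dive(\sigma_m\delta u+\delta\rho_mu')\bigr)$. By \eqref{Lerr}, \eqref{calm} and Lemma \ref{Lstokes}, this takes the form
\begin{equation}\label{Yeq}
\begin{gathered}
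\p_\tau Y=\cL Y-hf_0+\cR,\qquad Y(0)=0,\\
\|\cR\|_H\lesssim L^{-2/3}\bigl(\|Y\|_H+|h|\bigr)+\|w\|_{L^2(\cD)}+\|u'\|_{L^\infty(\cD)}X .
\end{gathered}
\end{equation}

\step{The sign of $h$}
For a moment, measure energies in the units of layer $m+1$. Corollary \ref{Cquiet} applies to that layer up to time $t_m$. It shows that $\frac12\int r^2\rho_{>m}\ge\bar E-CL^{-3/4}$.

For the primed solution, Lemma \ref{Linner}(2), \eqref{Gamp} and \eqref{A} give, for any $\tau_1\le\tau$,
\[
\frac12\int r^2\rho'_{>m}(\tau)\,dx\le\cE'_{m+1}(\tau_1)+N^C\bigl(L^{-3/4}+LX(\tau)\bigr).
\]
We may take $\tau_1=0$, for which $\cE'_{m+1}\le\bar E+CL^{-3/4}$. If $\tau\ge N^{-1}$, we may instead take the time given by the induction hypothesis. Returning to the units of layer $m$, we obtain
\begin{equation}\label{h}
h(\tau)\ge K\ka^3\Bigl(L^{-3/5}\,\mathbf 1_{\tau\ge1/N}-N^C\bigl(L^{-3/4}+LX(\tau)\bigr)\Bigr).
\end{equation}

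\step{The proof that $S<N^2$}
Suppose that $S=N^2$. With $\mu$ from Lemma \ref{Lspec}, set
\[
\mathcal Y=\sup_{[0,S]}e^{-\mu\tau}\|Y\|_H,\qquad\cH_\pm=\int_0^Se^{-\mu\tau}h_\pm\,d\tau,\qquad\mathcal I=\int_0^Se^{-\mu\tau}\|\cR\|_H\,d\tau,
\]
where $h_\pm=\max(\pm h,0)$, and let $\cH=\cH_++\cH_-$. By \eqref{X},
\begin{equation}\label{Xw}
e^{-\mu\tau}X(\tau)\lesssim\mathcal Y+\cH+\ka^{7/2}.
\end{equation}
Use \eqref{up}, \eqref{Xw} and, after an integration by parts in $\tau$, \eqref{w}. Then \eqref{Yeq} gives
\[
\mathcal I\lsa L^{-1/4}(\mathcal Y+\cH)+\ka^{7/2}.
\]
Since $\|Y(S)\|_H\lesssim1$ and $\mu\gtrsim1$, we have $e^{-\mu S}\|Y(S)\|_H\le\ka^4$. Apply Duhamel's formula to \eqref{Yeq}, forward from $0$ on the spectrum below $\mu$ and backward from $S$ on the rest. This gives $\mathcal Y\lesssim\cH+\mathcal I+\ka^4$. Therefore
\begin{equation}\label{YI}
\mathcal Y\lsa\cH+\ka^{7/2},\qquad\mathcal I\lsa L^{-1/4}\cH+\ka^{7/2}.
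\end{equation}
Inserting \eqref{Xw} and \eqref{YI} in \eqref{h}, we find
\begin{equation}\label{Hpm}
\cH_-\lsa\ka^3L^{-3/4}+\ka^2\cH,\qquad\cH\ge\ka^3L^{-3/5}.
\end{equation}

Now take the inner product of \eqref{Yeq} with $e^{-\tau\cL}P_*f_0$ and integrate:
\[
\int_0^Sh\,(f_0|e^{-\tau\cL}P_*f_0)_H\,d\tau=\int_0^S(\cR|e^{-\tau\cL}P_*f_0)_H\,d\tau-(Y(S)|e^{-S\cL}P_*f_0)_H .
\]
As $\cL$ is self-adjoint and $\tau\le N^2$, the factor $(f_0|e^{-\tau\cL}P_*f_0)_H$ lies between $e^{-1}$ and $1$ times $e^{-\mu\tau}\|P_*f_0\|_H^2$. By Lemma \ref{Lspec},
\[
e^{-1}\cH_+-\cH_-\le\|P_*f_0\|_H^{-1}(\mathcal I+\ka^4)\lsa\mathcal I+\ka^4 .
\]
With \eqref{YI} and the first bound in \eqref{Hpm}, this yields $\cH\lsa\ka^3L^{-3/4}+L^{-1/4}\cH$. Hence $\cH\lsa\ka^3L^{-3/4}$, which contradicts the second bound in \eqref{Hpm}.

\step{The loss of energy}
We now know that $S<N^2$, and so $X(S)=L^{-1/4}$. From \eqref{X} and the Cauchy--Schwarz inequality,
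\[
\|Y\|_{L^2(0,S;H)}\gtrsim N^{-1}L^{-1/4}.
\]
Write $U'_{\ge m}=Y+(\delta U_m-Y)+U_{\ge m}+\delta\Ui$, and estimate the last three terms in $L^2(0,S;H)$. They are, respectively, $\omega$ by Lemma \ref{Linner}(3), $\lsa L^{-3/8}$ by \eqref{Eq}, and $\lesssim(K\ka^3L)^{1/2}$ by Lemma \ref{Linner}(2) at level $m+1$. Hence
\[
\int_0^S\|U'_{\ge m}\|_H^2\,d\tau\gtrsim N^{-2}L^{-1/2}.
\]
By \eqref{Gamp} and \eqref{A}, $L\Gamma_m'\lsa L^{-3/4}$. Also $\cE_m'(0)\le\cE_m(0)$. Lemma \ref{Linner}(2) and \eqref{Eq} therefore give
\[
\cE'_m(S)\le\bar E+N^CL^{-3/4}-cN^{-2}L^{-1/2}\le\bar E-L^{-3/5}.
\]
This completes the induction.
\end{proof}

\section{The proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take the set $\{\pi^\xi:\xi\in\mathbb B\}$ and the profiles of Proposition \ref{Pquiet}. Then \eqref{quiet} follows from \eqref{Eq}. Since $E_m'\le\cE_m'$, \eqref{loud} follows from Proposition \ref{Pcascade}.
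\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\nu=\min(3/2-s,\,3/q)>0$. The norm of $B_0-e_3$ in $H^s\cap L^q$ is $O(r_0^\nu)$. We fix $r_0\le\epsilon_0/2$ so that this norm is at most $\epsilon_0/2$. The norm of layer $m$ is at most
\begin{equation}\label{tail}
C_N\la_m^{1/2}\ell_m^\nu=C_N\la^{1/2}\ell^\nu(K^{1/2}\ka^\nu)^m .
\end{equation}
We take $N$ so large that $K^{1/2}\ka^\nu\le1/2$. After $\la$ is chosen, we take $\ell$ so small that the sum over $m$ is at most $\epsilon_0/2$.

Let $\pi^n_0,\dots,\pi^n_n$ be the profiles of Theorem \ref{thm2}. Along a subsequence, $\pi^n_m$ converges in $C^\infty$ to some $\pi_m$, for every $m$. Define $b_0$ by \eqref{data} with these $\pi_m$ and with $n=\infty$. It has the properties stated in the theorem. For any $\vartheta_n\in[0,1]$, let $(b^n,u^n)$ be the solution with profiles $\pi^n_0,\dots,\pi^n_{n-1},\vartheta_n\pi^n_n$. By \eqref{tail}, its datum converges to $(b_0,0)$ in $H^s\cap L^q$.

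We first pass to the limit. By \eqref{energy}, \eqref{glob} and the Aubin--Lions lemma, a further subsequence satisfies $u^n\to u$ in $L^2_{\rm loc}$ and $B^n\to B$ locally uniformly. The limits obey the same bounds. In particular, $u$ is bounded and divergence free, with $\na u\in L^4$. For such fields, bounded solutions of the transport equation are unique and renormalized, and they are strongly stable, by DiPerna and Lions \cite{DL}. Hence $\Pi_m^n\to\Pi_m$ in $C([0,T];L^2)$, where $\Pi_m$ is determined by $u$ and $\pi_m$. The layers stay in the unit ball, and $\|\Pi_m^n\|_{L^2}^2\lesssim\la_m\ell_mL$ is summable in $m$. So $b^n\to b=B+\sum_m\Pi_mx^\perp$ in $C([0,T];L^2_{\rm loc})$, and $(b,u)$ solves both \eqref{red} and \eqref{mhd}.

Next we check the energy equality. The norms $\|\rho_m\|_{L^{6/5}}\lesssim\la_m\ell_m^{1/2}L$ are summable, so $\p_tu\in L^2_T(H^{-1})$. Thus $u\in C([0,T];L^2)$, and the momentum equation in \eqref{red} may be tested with $u$. The other two equations give $b-e_3\in C([0,T];L^2)$ and
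\[
\frac d{dt}\frac12\int r^2\rho_m\,dx=\int\rho_m\xh\cdot u\,dx,\qquad
\frac d{dt}\frac12\|B-e_3\|_{L^2}^2=-\int(B\cdot\na B)\cdot u\,dx .
\]
The layers have disjoint supports, and $B-e_3$ is orthogonal to $x^\perp$. Adding these identities, we obtain \eqref{energy} with equality.

It remains to distinguish the limits. The quantities $\min_{t\le t_m}E_m(t)$ pass to the limit, and they are determined by $u$. For fixed $n$, $\min_{t\le t_0}E_0(t)$ is a continuous function of $\vartheta_n$. By \eqref{quiet} and \eqref{loud}, it takes every value
\[
a\in\bigl[\bar E-L^{-3/5},\ \bar E-\tfrac12L^{-3/5}\bigr].
\]
For each such $a$, choose $\vartheta_n$ accordingly. The resulting solutions have the same datum and are pairwise distinct. Finally, the limits obtained with $\vartheta_n\equiv1$ and $\vartheta_n\equiv0$ satisfy \eqref{quiet} and \eqref{loud}, respectively, for every $m$. They therefore differ on each interval $[0,t_m]$, and $t_m\to0$.
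\end{proof}

\appendix

\section{The proof of Lemmas \ref{Lker} and \ref{Linertia}}

\begin{proof}[Proof of Lemma \ref{Lker}]
The kernel $\mathcal K_\varsigma$ of $e^{\varsigma\Delta}\mathbb P$ satisfies $|\na^k\mathcal K_\varsigma(x)|\lesssim(|x|+\sqrt\varsigma)^{-3-k}$ (see \cite{LR}). Hence
\begin{equation}\label{ker}
\int_0^\infty|\na^k\mathcal K_\varsigma(x)|\,d\varsigma\lesssim|x|^{-1-k}.
\end{equation}
The same pointwise bounds also give
\[
\int_0^\infty|\na\mathcal K_\varsigma(x)-\na\mathcal K_\varsigma(x')|\,d\varsigma\lesssim|x-x'|^{1/2}\bigl(|x|^{-5/2}+|x'|^{-5/2}\bigr).
\]

(1) The integrals of $|x-y|^{-2}$ and $|x-y|^{-5/2}$ over $y\in\cD$ are bounded uniformly in $x$ and $L$. This proves the first estimate. For the second, we have
\[
\|\mathcal K_\varsigma(x-\cdot)\|_{L^2(\cD)}\lesssim\min(\varsigma^{-3/4},\varsigma^{-5/4}),
\]
and $\|\na\mathcal K_\varsigma(x-\cdot)\|_{L^2(\cD)}\lesssim(1+\varsigma)^{-5/4}$ if $|x|\le1/4$. Both bounds are integrable in $\varsigma$.

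(2) The far field bound follows from the pointwise bound on $\na^k\mathcal K_\varsigma$, since $\|f\xh\|_{L^1}\le MR$. Next, the integral of $|\mathcal K_\varsigma(x-\cdot)|$ over any circle, with respect to arc length, is $O(\varsigma^{-1})$. As $f$ is constant on circles around the axis, and the weight $|\xh|=r$ turns the angular measure into arc length, we get $\|e^{\varsigma\Delta}\mathbb P(f\xh)\|_{L^\infty}\lesssim M\varsigma^{-1}$. Combining this with the $L^2$ and $L^\infty$ bounds of the kernel,
\[
\|e^{\varsigma\Delta}\mathbb P(f\xh)\|_{L^\infty}\lesssim M\min\bigl(Ra^{-3/2}\varsigma^{-3/4},\ \varsigma^{-1},\ R\varsigma^{-3/2}\bigr).
\]
Integrate in $\varsigma$, splitting at $a^6R^{-4}$ and at $R^2$.

(3) By \eqref{grad}, $\bar U=\cU_\varepsilon(\p_z\Phi\,e_3)$, where $\Phi$ is supported in $\{r\le2,\ |z|\le L\}$ and $|\p_z^k\Phi|\lesssim L^{-k}$. The integrals of $|x-y|^{-2}$ and $|x-y|^{-1}$ over that set are $O(1)$ and $O(\log L)$. We conclude by \eqref{ker}.
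\end{proof}

\begin{proof}[Proof of Lemma \ref{Linertia}]
Let $y=\cS(f\xh)$. Let $\phi$ be a symmetric divergence free Schwartz field with Fourier support away from the origin, and let $\psi=(-\Delta)^{-1}\phi$. Then $\|\na\psi\|_{L^6}\lesssim\|\phi\|_{L^2}$, and
\[
\int y\cdot\phi\,dx=\int f\,r\psi_r\,dx,\qquad\int\p_\tau y\cdot\phi\,dx=\int J\cdot\na(r\psi_r)\,dx .
\]
By \eqref{sym1} and duality,
\[
D:=\|y(0)\|_{L^2}+\|\p_\tau y\|_{L^1_\tau(L^2)}\lesssim R^2\|f(0)\|_{L^{6/5}}+R\|J\|_{L^1_\tau(L^{6/5})}.
\]
The difference $w=\cU_\varepsilon(f\xh)-y$ solves $\varepsilon\p_\tau w-\Delta w=-\varepsilon\p_\tau y$ with $w(0)=-y(0)$. The energy estimate gives first $\sup\|w\|_{L^2}\le D$, and then $\|\na w\|_{L^2_\tau(L^2)}^2\le2\varepsilon D^2$.
\end{proof}

\end{document}
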